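\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Lip}{Lip}

\title{Computational Thresholds and Optimal Mixing\\ for Multi-Spin Systems with Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
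\maketitle

\begin{abstract}
We study general $q$-spin systems with interaction $e^{J/\Delta}$ on graphs of large, possibly unbounded, degree $\Delta$. The symmetric matrix $J$ is arbitrary, and no girth or expansion is assumed.
\begin{itemize}
\item If the system has a unique, nondegenerate dominant phase, then its partition function has an FPRAS on all regular graphs of large degree, and an FPTAS for each fixed large degree. This gives a dichotomy: for almost every system, the problem either has an FPTAS for all large $\Delta$ or is NP-hard to approximate for all large $\Delta$.
\item If the limiting tree recursion is in the uniqueness regime and its fixed point is linearly stable, then the Glauber dynamics mixes in $O(n\log n)$ steps on all regular graphs of large degree. For the ferromagnetic and the antiferromagnetic Potts model with any fixed $q\ge3$, we obtain optimal mixing on all graphs of maximum degree $\Delta$ up to $1-o_\Delta(1)$ times the tree uniqueness threshold.
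\end{itemize}
Neither result uses a condition on worst-case pinnings. The main tool is a maximum principle over complex external fields, which derives a zero-free region from an entropy inequality for a single edge.
\end{abstract}

\section{Introduction}

A \emph{spin system} on a simple graph $G=(V,E)$ with $n$ vertices gives each vertex a spin in $[q]$. Fix a symmetric matrix $J\in\mathbb R^{q\times q}$ and a vector $h\in\mathbb R^q$. When $G$ is $\Delta$-regular, we consider the Gibbs distribution
\begin{equation}\label{eq:model}
\mu(\sigma)=\frac1{Z_G}\exp\Big(\frac1\Delta\sum_{uv\in E}J(\sigma_u,\sigma_v)+\sum_{v\in V}h(\sigma_v)\Big),\qquad \sigma\in[q]^V .
\end{equation}
The normalizing constant $Z_G$ is the \emph{partition function}. Interactions of order $1/\Delta$ are the scale on which the Ising and Potts models have their phase transitions.

The \emph{Glauber dynamics} repeatedly picks a uniformly random vertex and redraws its spin from $\mu$, given all other spins. Its \emph{mixing time} is the number of steps needed, from the worst start, to come within total variation distance $1/4$ of $\mu$. Its \emph{relaxation time} is the inverse of its spectral gap.

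Antiferromagnetic $2$-spin systems are well understood. In the uniqueness regime of the $\Delta$-regular tree, $Z_G$ can be approximated efficiently \cite{Wei06,SST14,LLY13} and the Glauber dynamics mixes in $O(n\log n)$ steps \cite{CLV21,CFYZ22,CE22}. In the non-uniqueness regime, approximation is NP-hard \cite{Sly10,SS14}.

For $q\ge3$, the known hardness results are governed by the \emph{dominant phases} of the system on random regular bipartite graphs \cite{GSV15,GSVY16}. General algorithms have not matched them. Dobrushin's condition and the zero-free disc of Barvinok and Sober\'on \cite{BS17} require $J$ to be small. The mean-field approximation allows any $J$, but determines $\log Z_G$ only up to $o_\Delta(1)\cdot n$ \cite{BM17,JKR19}.

Chen and Feng \cite{CF24} asked how to prove optimal mixing for multi-spin systems of unbounded degree. They obtained optimal relaxation times from \emph{coupling independence} under all pinnings. That property has been verified one model at a time, and since it forces rapid mixing, it cannot hold in the presence of a metastable phase. More recently, Chen and Liu \cite{CL26} treated multi-spin systems on graphs of girth at least five, and Yang \cite{Yan26} treated colorings of general graphs. This leaves the following question.

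\begin{center}\it
For a general multi-spin system, where is the computational threshold,\\ and when does the Glauber dynamics mix optimally on every graph?
\end{center}

For large $\Delta$, we answer the first part for almost every $(J,h)$. For the second part, we show that tree uniqueness suffices.

\paragraph{Organization of the paper}
Section~\ref{sec:apps} states the applications, and Section~\ref{sec:tech} gives the technical results and outlines their proofs. Section~\ref{sec:prelim} collects preliminaries. Sections~\ref{sec:zero}, \ref{sec:algo} and~\ref{sec:mix} prove the results on zeros, counting and mixing. Sections~\ref{sec:regular} and~\ref{sec:potts} derive the applications.

\subsection{Applications}\label{sec:apps}

Let $\cP$ be the set of distributions on $[q]$, and let $H$ be the Shannon entropy. We identify a spin with its point mass and write $J(x,y)=x^{\top}Jy$. A \emph{dominant phase} is a maximizer over $\cP\times\cP$ of
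\[
\Phi(x,y)=J(x,y)+h\cdot(x+y)+H(x)+H(y).
\]
It is \emph{nondegenerate} if the Hessian of $\Phi$ there is negative definite. These are the large-degree versions of the notions in \cite{GSV15}. Fixed real parameters are assumed to be available to any required precision.

\begin{theorem}[General Systems: Algorithm]\label{thm:count}
Suppose $(J,h)$ has a unique dominant phase, and it is nondegenerate. There are constants $\Delta_0$ and $C$ such that for every $\Delta\ge\Delta_0$, every $\Delta$-regular graph $G$ and every $\eps\in(0,1/2)$, one can approximate $Z_G$ within a factor $e^{\pm\eps}$
\begin{itemize}
\item deterministically, in time $(n/\eps)^{C\log\Delta}$;
\item with success probability $3/4$, in time $(n/\eps)^{C}$.
\end{itemize}
\end{theorem}

The hypothesis allows $\Phi$ to have other local maxima. The theorem therefore covers systems for which tree uniqueness fails and the Glauber dynamics is exponentially slow. Up to a null set, the hypothesis is also necessary.

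\begin{theorem}[General Systems: Dichotomy]\label{thm:dich}
For every $q\ge2$ and Lebesgue-almost every $(J,h)$, one of the following holds.
\begin{enumerate}
\item The dominant phase is unique and nondegenerate, so Theorem~\ref{thm:count} applies.
\item The dominant phases are $(x,y)$ and $(y,x)$ for some $x\ne y$. There is $c>0$ such that for every large $\Delta$, approximating $Z_G$ within a factor $e^{cn}$ on $\Delta$-regular graphs is NP-hard.
\end{enumerate}
If $J$ is positive semidefinite, the second case does not occur.
\end{theorem}

In particular, almost every ferromagnetic system is tractable on regular graphs of large degree, however large $J$ is. The new content of the dichotomy is its algorithmic half. The hardness half is an adaptation of \cite{Sly10,SS14,GSV15}, included for completeness.

We turn to the Glauber dynamics. As $\Delta\to\infty$, the tree recursion applies the map
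\[
R(x)_a\propto\exp\big(h(a)+J(a,x)\big)
\]
to the average of the children's marginals. In the limit, the averages that a boundary condition at depth $i$ can produce form the set $K_i$, where
\begin{equation}\label{eq:K}
K_0=\cP,\qquad K_{i+1}=\conv R(K_i).
\end{equation}
These compact convex sets are nested. We say that the system satisfies \emph{stable uniqueness} if $\bigcap_iK_i$ is a single point $\pi$ and the Jacobian of $R$ at $\pi$ has spectral radius less than $1$.

\begin{theorem}[General Systems: Mixing Time]\label{thm:mixreg}
Suppose $(J,h)$ satisfies stable uniqueness. There are constants $\Delta_0$ and $C$ such that on every $\Delta$-regular graph with $\Delta\ge\Delta_0$, the Glauber dynamics has relaxation time at most $Cn$ and mixing time at most $Cn\log n$.
\end{theorem}

Our last application is the \emph{Potts model}, in which each monochromatic edge has weight $e^\beta$. It is ferromagnetic for $\beta>0$ and antiferromagnetic for $\beta<0$. Here the graph need not be regular. Let
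\[
\beta^*_u=\sup\Big\{s>0:\ \frac{e^{sm}-1}{e^{sm}+q-1}<m\ \text{ for all } m\in(0,1]\Big\},\qquad
\beta^*_o=\frac{2(q-1)\log(q-1)}{q-2}.
\]

\begin{theorem}[Potts Model]\label{thm:potts}
Fix $q\ge3$ and $\eta\in(0,1)$. There is $\Delta_0$ such that for every $\Delta\ge\Delta_0$ and every graph of maximum degree at most $\Delta$, the following hold, with constants depending only on $q$ and $\eta$.
\begin{enumerate}
\item If $-(1-\eta)q\le\beta\Delta\le(1-\eta)\beta^*_u$, the Glauber dynamics has relaxation time $O(n)$ and mixing time $O(n\log n)$.
\item If $-(1-\eta)q\le\beta\Delta\le(1-\eta)\beta^*_o$, the partition function can be approximated as in Theorem~\ref{thm:count}.
\end{enumerate}
\end{theorem}

The three constants match known lower bounds as $\Delta\to\infty$. For even $q$, approximation is NP-hard once $e^\beta<1-q/\Delta$ \cite{GSV15}. Above the ferromagnetic uniqueness threshold, which is $(1+o(1))\beta^*_u/\Delta$, the dynamics is exponentially slow on random regular graphs \cite{CGG23}. Above the order--disorder threshold, which is $(1+o(1))\beta^*_o/\Delta$, approximation is \#BIS-hard \cite{GSVY16}.

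For the antiferromagnet, the tree threshold was established in \cite{BBBR23,WXY26}, and \cite{WXY26} records sampling up to this threshold on general graphs as open. For the ferromagnet, rapid mixing on all graphs up to the tree threshold is likewise expected \cite{Li26}. The asymptotically sharp results on general graphs that we know of require $q$ to be large \cite{BGP16,BCC22,CDK20,CDF24}. See \cite{Mia26,Nar26} for other recent algorithms for the ferromagnet.

Our results have three limitations. The constant $\Delta_0$ depends on the system, so we do not obtain the exact threshold for a fixed $\Delta$. Hard constraints, such as proper colorings, are not covered. Outside the uniqueness regime, we give a counting algorithm but no sampler.

\section{Technical Results and Proof Overview}\label{sec:tech}

\subsection{Dominance}

A \emph{centered system} is a pair $(\pi,J)$, where $\pi\in\cP$ has full support and $J$ is symmetric with $J(a,\pi)=0$ for every spin $a$. Given a real number $\Delta\ge1$, a graph $G$ of maximum degree at most $\Delta$, and $z\in\mathbb C$, let
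\[
Z_G(z)=\E_{\sigma\sim\pi^{\otimes V}}\exp\Big(\frac z\Delta\sum_{uv\in E}J(\sigma_u,\sigma_v)\Big).
\]
The Gibbs distribution of the centered system is the one with $z=1$. Section~\ref{sec:regular} reduces \eqref{eq:model} to this form. Write $D(x)=\sum_ax_a\log(x_a/\pi_a)$.

\begin{definition}[Dominance]\label{def:dom}
Let $\delta\in(0,1)$. A centered system is \emph{$\delta$-dominant} if
\[
J(x,y)\le(1-\delta)\big(D(x)+D(y)\big)\qquad\text{for all }x,y\in\cP .
\]
\end{definition}

\begin{theorem}[Zero-Freeness]\label{thm:zero}
For every $\delta$-dominant centered system there are $\rho>0$ and $\Delta_0$ with the following property. If $\Delta\ge\Delta_0$ and $G$ has maximum degree at most $\Delta$, then $Z_G(z)\neq0$ for every $z$ within distance $\rho$ of $[0,1]$. On this region, the branch of the logarithm vanishing at $z=0$ satisfies $|\log Z_G(z)|\le n$.
\end{theorem}

\begin{theorem}[Counting Algorithm]\label{thm:algo}
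In the setting of Theorem~\ref{thm:zero}, let $d$ be the maximum degree of $G$. Then $Z_G(1)$ can be approximated within a factor $e^{\pm\eps}$ in deterministic time $(n/\eps)^{O(\log(d+2))}$, and in randomized time $(n/\eps)^{O(1)}$. The constants depend only on the system.
\end{theorem}

\subsection{Optimal Mixing from Uniqueness}

For a centered system, the recursion is $R(x)_a\propto\pi_ae^{J(a,x)}$, and $R(\pi)=\pi$.

\begin{theorem}[Optimal Mixing]\label{thm:mix}
Suppose a centered system satisfies stable uniqueness. There is $\Delta_0$ such that for $\Delta\ge\Delta_0$ and every graph of maximum degree at most $\Delta$, the Glauber dynamics has relaxation time $O(n)$ and mixing time $O(n\log n)$. The constants depend only on the system.
\end{theorem}

\subsection{Proof Overview}

Inductive proofs of zero-freeness usually show that the partition function is nonzero under every pinning \cite{Bar16}. We cannot hope for this, since a pinning can bring a metastable phase into coexistence with the dominant one. Instead we prove non-vanishing only for induced subgraphs \emph{without} external fields. We pair it with an \emph{upper} bound that is valid for \emph{all} complex fields $g$:
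\[
|Z_U(g)|\le|Z_U(0)|\,e^{\Psi_U(g)} .
\]
The main part of $e^{\Psi_U}$ is a product of $L^p$ norms with degree-dependent exponents, as in Finner's inequality \cite{Fin92}. We add a small term proportional to $\sum_v\norm{g_v}$, so that the bound is exact at $g=0$ and has no error proportional to $|U|$.

To prove the bound, we take a field $g\neq0$ that maximizes the ratio of its two sides. If some $g_u$ is large, we delete $u$. Dominance then yields a constant gain, which beats all errors. If every $g_v$ is small, we use the first-order condition at the vertex with the strongest field. That vertex would have to be biased as strongly as its most biased neighbor, which linear stability forbids. Treating large and small fields separately is familiar from the theory of Kac potentials on lattices \cite{LP66,LMP99}. The maximum principle replaces the coarse-graining used there, which is unavailable on a general graph.

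Theorem~\ref{thm:algo} follows by Barvinok's interpolation \cite{Bar16}. For bounded degree we enumerate connected subgraphs, as Patel and Regts do \cite{PR17}. For unbounded degree we group the terms by spanning trees, following Penrose \cite{Pen67}, and estimate the sum by importance sampling. Deterministic interpolation for several models of unbounded degree was recently developed in \cite{YZ26}.

Theorem~\ref{thm:mix} uses a burn-in period followed by contraction, as in \cite{DF03,CDL12,EHS19}. After a constant time, neighborhood averages are close to $\pi$ with high probability. A step-by-step coupling need not contract even then, because we only control the spectral radius of a signed Jacobian. We therefore work with gradients of test functions. Changing one spin moves the joint law of its neighbors' updates by only $O(\Delta^{-1/2})$ in total variation. As a result, gradients propagate through the signed Jacobian itself, up to a vanishing error.

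\section{Preliminaries}\label{sec:prelim}

Fix a centered system. For $f\in\mathbb C^q$ and $x\in\cP$, write $x(f)=\sum_ax_af(a)$ and $\norm f^2=\pi(|f|^2)$. Let $\cC=\{f\in\mathbb C^q:\pi(f)=0\}$. The rows $J_a=J(a,\cdot)$ lie in $\cC$. Define the self-adjoint operator
\[
\mathsf Jf=\sum_a\pi_af(a)J_a .
\]
Up to conjugation, $\mathsf J$ is the Jacobian of $R$ at $\pi$. Take $x=\pi(1+sf)$ and $y=\pi(1+sk)$ in Definition~\ref{def:dom}, for real $f,k\in\cC$, and let $s\to0$. This shows that $\delta$-dominance implies
\begin{equation}\label{eq:opnorm}
\norm{\mathsf J}\le1-\delta .
\end{equation}

\subsection{The Variational Principle}

For real $f$ and $b>0$, the Gibbs variational principle states that
\[
\varphi(b,f):=b\log\pi(e^{f/b})=\max_{x\in\cP}\big\{x(f)-bD(x)\big\}.
\]
The maximizer is $x_{f/b}$, where $x_f\propto\pi e^f$.

\begin{lemma}\label{lem:phi}
Fix $\gamma\in(0,1/2)$. The following hold for $b\in[\gamma,1]$ and real $f,k\in\cC$, with constants depending only on $\pi$ and $\gamma$.
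\begin{enumerate}
\item[(a)] We have $\varphi\ge0$ and $\partial_b\varphi=-D(x_{f/b})$. The derivative in $f$ in direction $k$ is $x_{f/b}(k)$. All second derivatives of $\varphi$ are $O(1)$.
\item[(b)] We have $x_{f/b}(k)=\pi(fk)/b+O(\norm f^2\norm k)$.
\item[(c)] For each $r_0>0$ there is $\kappa>0$ such that $\varphi(b+\gamma,f)\le\varphi(b,f)-\kappa$ whenever $b\le1-\gamma$ and $\norm f\ge r_0/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking $x=\pi$ gives $\varphi\ge0$, and the first derivatives are immediate. With $x=x_{f/b}$, the second derivative in direction $(s,k)$ is $b^{-1}\Var_x(k-sf/b)$. It is bounded because $\Var_x(f/b)=\Var_x\log(x/\pi)$ is bounded on $\cP$. Part (b) is Taylor's theorem. For (c), note that $D(x_{sf})$ increases with $s>0$ and is positive for $f\ne0$. By compactness, $D(x_{f/b})$ is bounded below for $b\le1$ and $\norm f\ge r_0/2$. Now integrate $\partial_b\varphi$.
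\end{proof}

\subsection{Analytic Functions}

We use the following consequence of the Cauchy and Schwarz inequalities. Suppose $F:\cC\to\mathbb C$ is entire and $F(t)=O(1)$ for $\norm t\le1/r$. Then on this ball
\begin{equation}\label{eq:taylor}
F(t)=F(0)+L(t)+O(r^2\norm t^2),\qquad\text{where $L$ is linear and }\norm L=O(r).
\end{equation}
We also use \cite[Lemma 2.2.3]{Bar16}. For each $\rho>0$, it gives a number $\xi>1$ and a polynomial $p$ with $p(0)=0$ and $p(1)=1$ that maps the disc $|z|\le\xi$ into the $\rho$-neighborhood of $[0,1]$.

\section{Proof of the Zero-Freeness Result}\label{sec:zero}

In this section, constants in $O(\cdot)$ depend only on $(\pi,J,\delta)$. Put $\gamma=\delta/2$. We first choose $r_0>0$ small, which determines $\kappa$ in Lemma~\ref{lem:phi}(c). We then choose $\rho$ small compared with $r_0$ and $\kappa$, and set $\Delta_0=\rho^{-2}$. Fix $z\in\mathbb C$ and $z_0\in[0,1]$ with $|z-z_0|\le\rho$.

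For $U\subseteq V$ and fields $g\in\cC^U$, let
\[
Z_U(g)=\E_{\sigma\sim\pi^{\otimes U}}\exp\Big(\frac z\Delta\sum_{uv\in E(G[U])}J(\sigma_u,\sigma_v)+\sum_{v\in U}g_v(\sigma_v)\Big).
\]
Let $d_U(v)$ be the degree of $v$ in $G[U]$. Define
\begin{gather*}
b^U_v=1-\gamma-(1-\delta)\frac{d_U(v)}\Delta\in[\gamma,1-\gamma],\\
\psi(b,f)=\varphi(b,\re f)+\varphi(b,\im f)+\rho\norm f,\qquad
\Psi_U(g)=\sum_{v\in U}\psi(b^U_v,g_v).
\end{gather*}
The function $\psi$ is nonnegative, and it is nonincreasing in $b$. Hence $\Psi_{U-u}(g)\le\Psi_U(g)$.

\begin{proposition}\label{prop:ind}
For every $U\subseteq V$ we have $Z_U(0)\ne0$, and
\begin{align}
Z_U(0)&=(1+O(\rho))\,Z_{U-u}(0)&&\text{for all }u\in U,\label{eq:ratio}\\
|Z_U(g)|&\le|Z_U(0)|\,e^{\Psi_U(g)}&&\text{for all }g\in\cC^U.\label{eq:upper}
\end{align}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
By \eqref{eq:ratio}, $Z_G(z)$ is a product of $n$ analytic factors. Each is within $1/2$ of $1$, and each equals $1$ at $z=0$. Sum their principal logarithms.
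\end{proof}

We prove Proposition~\ref{prop:ind} by induction on $|U|$. The empty set is trivial. Fix $U$, assume the proposition for its proper subsets, and write $b_v=b_v^U$. The inductive step uses only non-vanishing and \eqref{eq:upper} for proper subsets, so the implicit constants do not accumulate.

\subsection{Delete One Vertex}

Given $u\in U$ and $g$, put $W=U-u$ and $\theta=d_U(u)/\Delta$. Let $\Gamma$ be the set of neighbors of $u$ in $U$. For $t\in\cC$, define
\[
N=|Z_W(0)|\,e^{\Psi_W(g)},\qquad F(t)=\frac1N\,Z_W\Big(g+\frac t\Delta\mathbf 1_\Gamma\Big).
\]
Here the field $t/\Delta$ is added at each vertex of $\Gamma$. Summing over the spin at $u$ gives
\begin{equation}\label{eq:cavity}
Z_U(g)=N\sum_a\pi_ae^{g_u(a)}F(zJ_a).
\end{equation}

\begin{lemma}\label{lem:cavity}
Suppose $\rho\le r\le1$ and $\rho+\norm{g_v}/b_v\le r$ for all $v\in W$. Then
\begin{equation}\label{eq:growth}
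|F(t)|\le\exp\big((\theta r+O(r^2))\norm t+O(r^2\norm t^2)\big)\qquad\text{for all }t\in\cC .
\end{equation}
In particular, $|F(0)|\le1$ and \eqref{eq:taylor} holds.
\end{lemma}

\begin{proof}
Let $v\in\Gamma$ and $k\in\cC$. Since $b_v^W\ge b_v$, Lemma~\ref{lem:phi}(a,b) and the Cauchy--Schwarz inequality give
\[
\psi(b^W_v,g_v+k)-\psi(b^W_v,g_v)\le\big(r+O(r^2)\big)\norm k+O(\norm k^2).
\]
Take $k=t/\Delta$ and sum over the $\theta\Delta$ vertices of $\Gamma$. Then apply \eqref{eq:upper} to $W$, and use $1/\Delta\le\rho^2\le r^2$.
\end{proof}

Apply the lemma with $g=0$ and $r=\rho$. Then $|F(0)|=1$ and $F(zJ_a)=F(0)+O(\rho)$. By \eqref{eq:cavity}, this proves \eqref{eq:ratio} for $U$, and therefore $Z_U(0)\neq0$.

It remains to prove \eqref{eq:upper}. For some constant $C_U$ independent of $g$,
\[
|Z_U(g)|\le C_U\prod_{v}e^{\varphi(1,\re g_v)}\le C_U\exp\Big(\Psi_U(g)-\rho\sum_v\norm{g_v}\Big).
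\]
Hence $|Z_U(g)|e^{-\Psi_U(g)}$ attains its maximum. If $g=0$ is a maximizer, we are done. Suppose instead that $g\ne0$ is a maximizer. Then
\begin{equation}\label{eq:max}
|Z_U(g)|\ge|Z_U(0)|\,e^{\Psi_U(g)}.
\end{equation}
The next two subsections derive a contradiction.

\subsection{Large Fields}

Suppose $\norm{g_u}\ge r_0$ for some $u$. For $v\in\Gamma$, let $y_v=x_{\re g_v/b_v}$. We have $b^W_v=b_v+(1-\delta)/\Delta$. We expand the first term of $\psi$ by Lemma~\ref{lem:phi}(a), with an error $O(\Delta^{-2})=O(\rho/\Delta)$. The other two terms of $\psi$ increase by at most $O(\rho/\Delta)$. This gives
\[
\psi\Big(b^W_v,\,g_v+\frac z\Delta J_a\Big)\le\psi(b_v,g_v)+\frac{z_0J(a,y_v)-(1-\delta)D(y_v)+O(\rho)}\Delta .
\]
Take absolute values in \eqref{eq:cavity}, and apply \eqref{eq:upper} to $W$. Evaluating the sum over $a$ by the variational principle, we obtain
\[
|Z_U(g)|\le|Z_W(0)|\exp\Big(\sum_{v\in W}\psi(b_v,g_v)+S+O(\rho)\Big),
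\]
where
\[
S=\max_{x\in\cP}\Big\{x(\re g_u)-D(x)+\frac1\Delta\sum_{v\in\Gamma}\big(z_0J(x,y_v)-(1-\delta)D(y_v)\big)\Big\}.
\]
By dominance and $0\le z_0\le1$, each summand is at most $(1-\delta)D(x)$. Since $1-(1-\delta)\theta=b_u+\gamma$, it follows that $S\le\varphi(b_u+\gamma,\re g_u)$.

One of $\re g_u$ and $\im g_u$ has norm at least $r_0/2$. In either case, Lemma~\ref{lem:phi}(a,c) gives $S\le\psi(b_u,g_u)-\kappa$. Together with \eqref{eq:ratio}, this yields
\[
|Z_U(g)|\le|Z_U(0)|\,e^{\Psi_U(g)-\kappa+O(\rho)} .
\]
For small $\rho$, this contradicts \eqref{eq:max}.

\subsection{Small Fields}

Now suppose $\norm{g_v}<r_0$ for all $v$. Choose $u$ to maximize $\norm{g_u}/b_u$, and put
\[
r=\rho+\norm{g_u}/b_u=O(r_0).
\]
Then $g_u\neq0$, and Lemma~\ref{lem:cavity} applies.

We first sharpen the bound on the linear part $L$ of $F$. By \eqref{eq:max}, \eqref{eq:ratio} and $\Psi_W\le\Psi_U$,
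\begin{equation}\label{eq:lower}
|Z_U(g)|\ge(1-O(r))N .
\end{equation}
On the other hand, \eqref{eq:cavity} and \eqref{eq:taylor} give $|Z_U(g)|\le N(|F(0)|+O(r))$. Hence $|F(0)|\ge1-O(r)$. Choose $t$ with $\norm t=r^{-1/2}$ such that $L(t)$ has modulus $\norm L\,r^{-1/2}$ and the same argument as $F(0)$. By \eqref{eq:taylor} and \eqref{eq:growth},
\[
1+\norm L\,r^{-1/2}-O(r)\le|F(t)|\le1+\theta r^{1/2}+O(r).
\]
Therefore
\begin{equation}\label{eq:L}
\norm L\le\theta r+O(r^{3/2}).
\end{equation}

Next, replace $g_u$ by $(1+s)g_u$ for real $s$, and let $\partial$ denote the derivative at $s=0$. By Lemma~\ref{lem:phi}(a,b),
\[
\partial\Psi_U(g)=\frac{\norm{g_u}^2}{b_u}+\rho\norm{g_u}+O(\norm{g_u}^3)=\norm{g_u}\big(r+O(r^2)\big).
\]
Since $g$ is a maximizer, $\partial\log|Z_U(g)|=\partial\Psi_U(g)$. With \eqref{eq:lower}, this gives
\begin{equation}\label{eq:dlower}
|\partial Z_U(g)|\ge N\norm{g_u}\big(r-O(r^2)\big).
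\end{equation}

We can also differentiate \eqref{eq:cavity}, in which neither $N$ nor $F$ depends on $g_u$. Using \eqref{eq:taylor} and $\pi(g_u)=0$,
\[
\frac{\partial Z_U(g)}N=\sum_a\pi_ag_u(a)e^{g_u(a)}F(zJ_a)
=F(0)\,\pi(g_u^2)+zL(\mathsf Jg_u)+O(\norm{g_u}r^2).
\]
We have $|F(0)|\le1$, $\norm{g_u}\le b_ur$ and $|z|\le1+r$. By \eqref{eq:opnorm} and \eqref{eq:L},
\[
|\partial Z_U(g)|\le N\norm{g_u}\big(b_ur+(1-\delta)\theta r+O(r^{3/2})\big)
=N\norm{g_u}\big((1-\gamma)r+O(r^{3/2})\big).
\]
For small $r_0$, this contradicts \eqref{eq:dlower}. Proposition~\ref{prop:ind} follows. \qed

\section{A Counting Algorithm for Unbounded Degree}\label{sec:algo}

We now prove Theorem~\ref{thm:algo}. Below, $C$ denotes constants that depend only on the system.

Write $\log Z_G(z)=\sum_{k\ge1}c_kz^k$, and take $p$ and $\xi$ from Section~\ref{sec:prelim}. By Theorem~\ref{thm:zero}, the $k$-th Taylor coefficient of $\log Z_G(p(z))$ has modulus at most $n\xi^{-k}$. So the first $K=O(\log(n/\eps))$ of these coefficients sum to $\log Z_G(1)\pm\eps/2$. Their sum is an explicit linear combination of $c_1,\dots,c_K$ with coefficients of modulus at most $C^K$. It therefore suffices to find $c_1,\dots,c_K$ with additive error $\eps C^{-K}$.

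\subsection{An Expansion over Trees}

Give each edge its own variable $\zeta_e$ in place of $z/\Delta$. For $A\subseteq E$, let
\[
Z[A]=\E\exp\Big(\sum_{uv\in A}\zeta_{uv}J(\sigma_u,\sigma_v)\Big).
\]
The power series $\log Z[A]$ consists of those monomials of $\log Z[E]$ that are supported in $A$. Since $Z[A]$ factorizes over components, every monomial has connected support.

Fix an order on $E$. For a subtree $\tau$ of $G$, let $B(\tau)$ be the set of edges outside $\tau$ that close a cycle with $\tau$ and are the largest edge on that cycle. A connected edge set $A$ has minimum spanning tree $\tau$ exactly when $\tau\subseteq A\subseteq\tau\cup B(\tau)$. By inclusion--exclusion,
\[
\log Z[E]=\sum_\tau w_\tau,\qquad w_\tau=\sum_{A\subseteq\tau}(-1)^{|\tau\setminus A|}\log Z[A\cup B(\tau)].
\]
Now set every $\zeta_e=z/\Delta$. Then $w_\tau$ is divisible by $z^{|\tau|}$, so
\begin{equation}\label{eq:ck}
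c_k=\sum_{j=1}^k\ \sum_{|\tau|=j}[z^k]w_\tau .
\end{equation}
Each term involves at most $k+1$ vertices and can be computed by brute force in time $C^k\operatorname{poly}(n)$. There are at most $n(4d)^j$ subtrees with $j$ edges. Enumerating them gives the deterministic algorithm.

\subsection{Sample the Trees}

We need a standard high-temperature estimate.

\begin{lemma}\label{lem:high}
There is $c>0$ such that if $\sum_{e\in A:\,e\ni v}|\zeta_e|\le c$ for all $v$, then $Z[A]\neq0$ and $|\log Z[A]|\le|V(A)|$.
\end{lemma}

\begin{proof}
Choose $c$ with $c\max|J|\le1/40$. For $U\subseteq V(A)$, define $Z_U(g)$ as in Section~\ref{sec:zero}, using the edges of $A$, the weights $\zeta_e$ and arbitrary complex fields. We show by induction on $|U|$ that
\[
|Z_U(0)/Z_{U-u}(0)-1|\le1/4,\qquad|Z_U(g)|\le|Z_U(0)|\,e^{2\sum_v\norm{g_v}_\infty}.
\]
Fixing the spin at $u$ adds a field $k$ on $U-u$ with $\sum_v\norm{k_v}_\infty\le1/40$. The function $s\mapsto Z_{U-u}(sk)/Z_{U-u}(0)-1$ vanishes at $0$ and is bounded by $e^2+1$ for $|s|\le40$. The Schwarz lemma gives the first claim.

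For the second claim, we induct on the number of nonzero fields. Write $e^{g_u}=1+(e^{g_u}-1)$, and put $s=\norm{g_u}_\infty$. Summing the second part over the spin at $u$, we see that the field $g_u$ costs a factor of at most $1+\frac43e^{1/20}(e^s-1)\le e^{2s}$.
\end{proof}

Let $\tau$ have $j\le k$ edges. Root it at its smallest vertex, and let $n_v$ be the number of children of $v$. Fix $|z|=c/3$ and put $\zeta_e=z/\Delta$ on $B(\tau)$. Let the variable of each edge from $v$ to a child range over the disc of radius $c/(3n_v)$.

Lemma~\ref{lem:high} applies throughout this polydisc, so $|w_\tau|\le2^j(j+1)$ there. Also, $w_\tau$ vanishes when any variable of $\tau$ is zero. Since $n_v\le\Delta$, the point $\zeta_e=z/\Delta$ lies in the polydisc. Apply the Schwarz lemma in each variable, and then Cauchy's estimate in $z$. This gives
\[
|[z^k]w_\tau|\le(3/c)^k\,2^j(j+1)\prod_v(n_v/\Delta)^{n_v}\le C^k\Delta^{-j}\prod_vn_v!\,.
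\]

Now draw a uniformly random rooted plane tree with $j$ edges; there are $\mathrm{Cat}_j\le4^j$ of them. Map its root to a uniform vertex of $G$, and map each child to a uniform neighbor of its parent's image. Accept if the map is defined and injective and the root goes to the smallest vertex of the image. A given $\tau$ is accepted with probability
\[
p_\tau=\frac1{n\,\mathrm{Cat}_j}\prod_v\frac{n_v!}{\deg_G(v)^{n_v}}\ge\frac{\prod_vn_v!}{n(4\Delta)^j}.
\]
Output $[z^k]w_\tau/p_\tau$ on acceptance, and $0$ otherwise. This is an unbiased estimator of the inner sum in \eqref{eq:ck}, and it is bounded by $nC^k$. By Hoeffding's inequality, $(nC^K/\eps)^{O(1)}$ samples give all the $c_k$ to the required accuracy. This proves Theorem~\ref{thm:algo}. \qed

\section{Proof of the Mixing Result}\label{sec:mix}

We add a neutral symbol $*$ to the spins and identify it with $\pi\in\cP$. For $\sigma\in([q]\cup\{*\})^V$, and more generally for $\sigma\in\cP^V$, define
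\[
m_v(\sigma)=\pi+\frac1\Delta\sum_{u\sim v}(\sigma_u-\pi)\in\cP .
\]
In the continuous-time dynamics, each vertex $v$ draws a new spin from $R(m_v(\sigma))$ at rate $1$. On $[q]^V$ this is the Glauber dynamics.

Let $f:[q]^V\to\mathbb R$ be $1$-Lipschitz for the Hamming distance. Extend $f$ by averaging each $*$ independently over $\pi$. Let $f_t(\sigma)$ be the expectation of $f$ at time $t$, starting from $\sigma$. With $\sd$ denoting the standard deviation under $\pi$, put
\[
\ell_v(\sigma,t)=\sd\big(a\mapsto f_t(\sigma^{v\gets a})\big),\qquad \ell(t)=\max_{v,\sigma}\ell_v(\sigma,t).
\]
Then $\ell(0)\le1$, and on $[q]^V$ we have $\Lip(f_t)\le C\ell(t)$. Our goal is a constant $T$ with $\Lip(f_T)\le1/2$. Constants $C$ depend only on the system, while constants $C_T$ may also depend on $T$.

\subsection{Propagate the Gradient}

For $m\in\cP$, let $\lambda(m)$ be the norm, with respect to $\sd$, of the linear map
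\[
k\longmapsto\big(a\mapsto\Cov_{R(m)}(J_a,k)\big).
\]
The function $\lambda$ is continuous, and $\lambda(\pi)=\norm{\mathsf J}<1$. Put $\Lambda=\max(1,\max_m\lambda(m))$.

\begin{lemma}\label{lem:grad}
Let $Y_t$ be the dynamics started from $\sigma^{v\gets*}$ in which $v$ is never updated. For each $T$, if $\Delta$ is large enough, then for all $s\le T$,
\[
\ell_v(\sigma,s)\le Ce^{-s}+\int_0^se^{-t}\,\frac1\Delta\sum_{u\sim v}\E\big[\lambda(m_u(Y_t))\,\ell_u(Y_t,s-t)\big]\,dt .
\]
\end{lemma}

\begin{proof}
Write $\hat\omega=\omega^{v\gets*}$ and $d_s(\omega)=f_s(\omega)-f_s(\hat\omega)$. Let $\mathcal L$ be the generator of the dynamics in which $v$ is never updated. An update at $v$ erases the difference between $\omega$ and $\hat\omega$. The backward equation therefore gives $\partial_sd_s=(\mathcal L-1)d_s+Q_s$, where
\[
Q_s(\omega)=\sum_{u\sim v}\sum_{c\in[q]}\big(R(m_u(\omega))-R(m_u(\hat\omega))\big)_c\,f_s(\hat\omega^{u\gets c}).
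\]
Let $Y^a_t$ evolve under $\mathcal L$ from $\sigma^{v\gets a}$. By Duhamel's formula,
\begin{equation}\label{eq:duhamel}
d_s(\sigma^{v\gets a})=e^{-s}\,\E\,d_0(Y^a_s)+\int_0^se^{-t}\,\E\,Q_{s-t}(Y^a_t)\,dt .
\end{equation}
Here $|d_0|\le1$. If $\omega_v=a$, then $m_u(\omega)-m_u(\hat\omega)=(a-\pi)/\Delta$ for $u\sim v$. Expanding $R$ to first order gives
\[
Q_s(\omega)=\frac1\Delta\sum_{u\sim v}\Cov_{R(m_u(\hat\omega))}\big(J_a,f_s(\hat\omega^{u\gets\cdot})\big)+O(\ell(s)/\Delta).
\]

The processes $\hat Y^a$ and $Y$ differ only in the update laws at neighbors of $v$. Each such update contributes $O(\Delta^{-2})$ to the relative entropy of the two path laws. In expectation there are at most $t\Delta$ such updates by time $t$. By Pinsker's inequality, the laws of $\hat Y^a_t$ and $Y_t$ are within total variation distance $O(\sqrt{t/\Delta})$.

Each covariance above is $O(\ell(s))$, so we may replace $\hat Y^a_t$ by $Y_t$ in \eqref{eq:duhamel} at a small cost. After this replacement, the main term depends on $a$ only through $J_a$. Taking $\sd$ over $a$ proves the claimed inequality with the additional term
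\[
C\int_0^se^{-t}\sqrt{(1+t)/\Delta}\ \ell(s-t)\,dt .
\]
In particular, $\ell(s)\le C+C\int_0^s\ell(t)\,dt$, so $\ell(s)\le Ce^{Cs}$. The additional term is therefore at most $C_T\Delta^{-1/2}$. For large $\Delta$ this is at most $e^{-s}$, for all $s\le T$.
\end{proof}

We iterate Lemma~\ref{lem:grad} using a random walker. The walker starts at $v$ and jumps at the points $t_1<\dots<t_M$ of a rate-one Poisson process on $[0,T]$. At a jump it moves to each neighbor with probability $1/\Delta$, and it is killed with the remaining probability. Let $v_i$ be its position after the $i$-th jump.

Given this trajectory, let $Y_t$ be the dynamics from $\sigma$ in which the walker's current vertex is set to $*$ and is not updated. The remainder after $k$ iterations of the lemma is at most $C_T(\Lambda T)^k/k!$, which tends to zero. Hence
\begin{equation}\label{eq:FK}
\ell_v(\sigma,T)\le C\,\E\prod_{i=1}^M\lambda\big(m_{v_i}(Y_{t_i})\big),
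\end{equation}
where the product is zero if the walker is killed.

\subsection{Burn-In}

Let $y(t)\in\cP^V$ solve $\dot y_u=R(m_u(y))-y_u$ with $y(0)=\sigma$.

\begin{lemma}\label{lem:burn}
\begin{enumerate}
\item[(a)] As $t\to\infty$, we have $m_w(y(t))\to\pi$, uniformly over $\Delta$, $G$, $\sigma$ and $w$.
\item[(b)] Given the walker's trajectory, $\E|m_w(Y_t)-m_w(y(t))|\le C_T(M+1)\Delta^{-1/2}$ for all $w$ and all $t\le T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each set $K_i$ in \eqref{eq:K} is convex and contains $\pi$. Suppose that all $y_u(t)$ are within $\eta$ of $K_i$ for $t\ge s$. Then so are all $m_u(y(t))$, and hence $R(m_u(y(t)))$ is within $C\eta$ of $K_{i+1}$. Solving the differential equation shows that $y_u(t)$ is within $C\eta+Ce^{-(t-s)}$ of $K_{i+1}$. By induction on $i$, the distance from $y_u(t)$ to each $K_i$ tends to zero uniformly. Since $K_i$ decreases to $\{\pi\}$, the claim follows.

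(b) At a vertex $u$ that the walker never visits,
\[
Y_t(u)=\sigma_u+\int_0^t\big(R(m_u(Y_s))-Y_s(u)\big)\,ds+X_u(t).
\]
The martingales $X_u$ never jump simultaneously, so they are orthogonal. They satisfy $\E|X_u(t)|^2=O(t)$. Sum over the neighbors of $w$ and divide by $\Delta$. The visited vertices contribute at most $C_T(M+1)/\Delta$. Thus $e(t)=\max_w\E|m_w(Y_t)-m_w(y(t))|$ satisfies
\[
e(t)\le C_T(M+1)\Delta^{-1/2}+C\int_0^te(s)\,ds .
\]
Gr\"onwall's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Choose $\eta>0$ and $\lambda_0<1$ such that $\lambda(m)\le\lambda_0$ whenever $|m-\pi|\le2\eta$. By Lemma~\ref{lem:burn}(a), there is a constant $T_0$ such that $|m_w(y(t))-\pi|\le\eta$ for $t\ge T_0$. Let $T>T_0$.

Condition on the walker's trajectory, and apply Lemma~\ref{lem:burn}(b) with Markov's inequality. The probability that some factor in \eqref{eq:FK} with $t_i\ge T_0$ exceeds $\lambda_0$ is at most $C_T(M+1)^2\Delta^{-1/2}$. Hence
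\[
\Lip(f_T)\le C\exp\big((\Lambda-1)T_0-(1-\lambda_0)(T-T_0)\big)+C_T\Delta^{-1/2}\,\E\big[(M+1)^2\Lambda^M\big].
\]
Choose $T$, and then $\Delta_0$, so that the right-hand side is at most $1/2$.

Applied to an eigenfunction, this bound shows that the continuous-time spectral gap is at least $(\log2)/T$. The discrete chain therefore has relaxation time $O(n)$. Applied repeatedly to indicator functions, it shows that the total variation distance at time $kT$ is at most $n2^{-k}$. So for some integer $S=O(n\log n)$, a Poisson number of discrete steps with mean $S$ brings the distance below $1/8$.

Finally, the discrete chain stays put with probability bounded away from zero. Its laws after $j$ and $j+1$ steps therefore differ by $O(j^{-1/2})$. Hence its laws after $j+S$ and $j+\mathrm{Poisson}(S)$ steps differ by $O(\sqrt{S/j})$. This is at most $1/8$ for some $j=O(S)$.
\end{proof}

\section{General Spin Systems on Regular Graphs}\label{sec:regular}

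\subsection{Center the System}

Suppose $R(\pi)=\pi$, and put $\bar J(a,c)=J(a-\pi,c-\pi)$. Then $(\pi,\bar J)$ is a centered system with the same map $R$. We have
\[
J(a,c)=\bar J(a,c)+J(a,\pi)+J(\pi,c)-J(\pi,\pi),\qquad \pi_a\propto e^{h(a)+J(a,\pi)}.
\]
It follows that on a $\Delta$-regular graph the two systems have the same Gibbs distribution. Writing $\bar Z_G$ for the partition function of the centered system, we also get
\begin{equation}\label{eq:center}
Z_G=e^{n\Phi(\pi,\pi)/2}\,\bar Z_G(1),\qquad
\Phi(x,y)-\Phi(\pi,\pi)=\bar J(x,y)-D(x)-D(y).
\end{equation}

\begin{proof}[Proof of Theorems~\ref{thm:count} and~\ref{thm:mixreg}]
A dominant phase $(x,y)$ satisfies $x=R(y)$ and $y=R(x)$. If it is unique, then by symmetry it is $(\pi,\pi)$ for a fixed point $\pi$. By \eqref{eq:center}, the ratio $\bar J(x,y)/(D(x)+D(y))$ is less than $1$ away from $(\pi,\pi)$. Its upper limit at $(\pi,\pi)$ is $\norm{\bar{\mathsf J}}$, and nondegeneracy says exactly that $\norm{\bar{\mathsf J}}<1$. By compactness, the centered system is $\delta$-dominant for some $\delta>0$. Theorem~\ref{thm:count} now follows from Theorem~\ref{thm:algo}.

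By Brouwer's theorem $R$ has a fixed point, and every fixed point lies in all the $K_i$. Under stable uniqueness, we center at this point and apply Theorem~\ref{thm:mix}.
\end{proof}

\subsection{The Dichotomy}

\begin{lemma}\label{lem:hard}
If the dominant phases are exactly $(x,y)$ and $(y,x)$ with $x\ne y$, then the hardness statement in Theorem~\ref{thm:dich} holds.
\end{lemma}

\begin{proof}
Let $\Phi^*=\Phi(x,y)$, and note that
\begin{equation}\label{eq:gap}
\alpha:=2\Phi(x,y)-\Phi(x,x)-\Phi(y,y)=-J(x-y,x-y)>0 .
\end{equation}
For a cubic graph $G_0$ on $m$ vertices, let $\nu(G_0)$ be the minimum number of edges left uncut by a bipartition. For some constant $\eta_0>0$, it is NP-hard to estimate $\nu(G_0)$ within $\eta_0m$ \cite{AK00}.

Let $s_0>0$ be small. Put $k=\lfloor s_0\Delta\rfloor$, $s=k/\Delta$ and $N=\Delta-3k$. Replace each vertex $i$ of $G_0$ by a complete bipartite graph with sides $A_i,B_i$ of size $N$. For each edge $ij$, add a $k$-regular bipartite graph between $A_i$ and $A_j$, and another between $B_i$ and $B_j$. The resulting graph $G$ is $\Delta$-regular and has $n=2Nm$ vertices. For $x_i,y_i\in\cP$, define
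\[
\Theta=\sum_i\big(\Phi(x_i,y_i)-3sJ(x_i,y_i)\big)+s\sum_{ij\in E(G_0)}\big(J(x_i,x_j)+J(y_i,y_j)\big).
\]

Consider the product measure with marginals $x_i$ on $A_i$ and $y_i$ on $B_i$. The variational principle gives $\log Z_G\ge N\max\Theta$.

For the converse, fix the empirical distributions $x_i,y_i$ of all sides. There are at most $(N+1)^{2qm}$ choices. They determine the field terms and the energy inside the gadgets. Under the corresponding product measure, each compatible configuration has probability $\exp(-N\sum_i(H(x_i)+H(y_i)))$. The energy $X$ of the added edges changes by $O(s)$ when one spin changes. The bounded differences inequality therefore gives $\log\E e^X\le\E X+O(s^2Nm)$. Altogether,
\[
N^{-1}\log Z_G=\max\Theta+O\big(m(s^2+N^{-1}\log N)\big).
\]

Now move each $(x_i,y_i)$ to the nearest dominant phase, at distance $d_i$. This decreases $\Theta$ by at most $\sum_i\big(O(sd_i)-(\Phi^*-\Phi(x_i,y_i))\big)$. By compactness, that sum is at most $o(s)m$ as $s\to0$. When every gadget is in a dominant phase, $\Theta$ equals $m\Phi^*$ minus $s\alpha$ for each edge of $G_0$ joining equal phases. Hence
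\[
N^{-1}\log Z_G=m\Phi^*-s\alpha\,\nu(G_0)+m\big(o(s)+O(N^{-1}\log N)\big).
\]
Choose $s_0$ small, then $c$ small and $\Delta$ large. An estimate of $\log Z_G$ within $cn$ then determines $\nu(G_0)$ within $\eta_0m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dich}]
The function $(J,h)\mapsto\max\Phi$ is convex, so it is differentiable almost everywhere. Each dominant phase supplies the subgradient $(\frac12(xy^\top+yx^\top),\,x+y)$. This subgradient determines $x+y$ and $(x-y)(x-y)^\top$, and hence the unordered pair $\{x,y\}$. So for almost every $(J,h)$, the dominant phase is unique up to exchanging $x$ and $y$.

If $x\ne y$, Lemma~\ref{lem:hard} applies, and \eqref{eq:gap} shows that $J$ is not positive semidefinite.

If $x=y=\pi$, then $\norm{\bar{\mathsf J}}\le1$, and degeneracy forces $\det(I-\bar{\mathsf J}^2)=0$. This is a polynomial equation in $(J,\pi)$ that fails at $J=0$, so it defines a null set. The corresponding pairs $(J,h)$ lie in the image of a null set under the smooth map $(J,\pi,t)\mapsto(J,\log\pi-J\pi+t\mathbf 1)$. Its domain and range have equal dimension, so the image is null.
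\end{proof}

\section{The Potts Model}\label{sec:potts}

Let $\pi$ be uniform and $J(a,c)=\beta^*(\mathbf 1[a=c]-1/q)$. This system is centered, and $\norm{\mathsf J}=|\beta^*|/q$. On any graph, it is the Potts model with $\beta=\beta^*/\Delta$, up to an explicit factor in the partition function.

\begin{lemma}\label{lem:potts}
Stable uniqueness holds for $-q<\beta^*<\beta^*_u$.
\end{lemma}

\begin{proof}
Letting $m\to0$ in the definition of $\beta_u^*$ gives $\beta^*_u\le q$. Hence $\norm{\mathsf J}<1$. It remains to show that $K_i$ shrinks to $\pi$.

Suppose $\beta^*=-tq$ with $0\le t<1$. Put $X=qx$ and
\[
\mathcal V(x)=\Var_\pi\sqrt X=1-\pi(\sqrt X)^2 .
\]
This function vanishes only at $\pi$, and its sublevel sets are convex. The map $s\mapsto e^{t(1-s^2)/2}$ is $\sqrt t$-Lipschitz, and Jensen's inequality gives $\pi(e^{t(1-X)})\ge1$. Therefore
\[
\mathcal V(R(x))=\frac{\Var_\pi e^{t(1-X)/2}}{\pi(e^{t(1-X)})}\le t\,\mathcal V(x).
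\]
It follows that $\mathcal V\le t^i$ on $K_i$.

Suppose $0<\beta^*<\beta^*_u$. We use instead the convex function $\mathcal V(x)=(q\max_ax_a-1)/(q-1)$. Jensen's inequality gives $\sum_{c\ne a}e^{\beta^*x_c}\ge(q-1)e^{\beta^*(1-x_a)/(q-1)}$. Hence
\[
\mathcal V(R(x))\le\frac{e^{\beta^*\mathcal V(x)}-1}{e^{\beta^*\mathcal V(x)}+q-1}.
\]
The right-hand side is continuous and increasing in $\mathcal V(x)$, and it is less than $\mathcal V(x)$ when $\mathcal V(x)>0$. So $\max_{K_i}\mathcal V\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:potts}]
The case $\beta=0$ is trivial. Otherwise, let $\beta^*$ be the endpoint of the stated interval that has the same sign as $\beta$. We apply the technical results with the real parameter $\beta^*/\beta\ge\Delta$ in place of $\Delta$. Part~1 follows from Lemma~\ref{lem:potts} and Theorem~\ref{thm:mix}.

For part~2, it suffices to show that $(\pi,\pi)$ is the unique dominant phase and that $|\beta^*|<q$. Dominance then follows as in Section~\ref{sec:regular}, and Theorem~\ref{thm:algo} applies.

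Suppose $-q<\beta^*<0$. A dominant phase satisfies $x=R(y)$ and $y=R(x)$, so $x$ and $y$ lie in every $K_i$. By Lemma~\ref{lem:potts}, both equal $\pi$.

Suppose $0<\beta^*<\beta^*_o$. Then $\pi$ is the unique maximizer of the Curie--Weiss functional $\frac{\beta^*}2\sum_ax_a^2+H(x)$ \cite{EW90}, and hence of $x\mapsto\Phi(x,x)$. Since $J$ is positive semidefinite, $2\Phi(x,y)\le\Phi(x,x)+\Phi(y,y)$. So $(\pi,\pi)$ is the unique dominant phase. This holds for every $\beta^*\in(0,\beta^*_o)$, so the second-order condition at $\pi$ gives $\beta^*_o\le q$. Hence $\beta^*<q$.
\end{proof}

\end{document}
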